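\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\normalfont(\arabic*)}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Kemperman structure theorem for inseparable field extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L/F$ be a field extension, not assumed to be separable or algebraic, and let $A$ and $B$ be non-zero finite-dimensional $F$-subspaces of $L$. We classify the pairs $(A,B)$ whose products span a space of dimension less than $\dim A+\dim B$. They are built from three elementary families by three explicit lifting operations. One of the families comes from regular conics, which need not be smooth in characteristic $2$. This solves, for all field extensions, the critical pair problem of Bachoc, Serra and Z\'emor. As a special case, it describes the highly isotropic tensor products of quasilinear $p$-forms for every prime $p$. The starting point is a complementation argument used by Scully for quasilinear quadratic forms.
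\end{abstract}

\section{Introduction}\label{SECintro}

A basic problem in additive combinatorics is to describe the pairs of finite sets that have a very small sumset. In an abelian group, Kneser's theorem gives the relevant lower bound, and Kemperman \cite{Kem} found a recursive description of all pairs with $|A+B|<|A|+|B|$. The same problem can be posed for subspaces of a field.

Let $L/F$ be a field extension, and let $A$ and $B$ be non-zero finite-dimensional $F$-subspaces of $L$. Write $AB$ for the span of the products $ab$ with $a\in A$ and $b\in B$. The \emph{stabilizer} $G=G(AB)=\{g\in L\mid gAB\subseteq AB\}$ is a finite extension of $F$, and the analogue of Kneser's theorem states that
\[ \dim AB\geq \dim GA+\dim GB-[G:F]. \]
Hou, Leung and Xiang proved this under a separability hypothesis \cite{HLX}. Hou conjectured that the hypothesis is unnecessary, and Bachoc, Serra and Z\'emor proved that it is \cite{BSZ2}.

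Let us call $(A,B)$ \emph{critical} if $\dim AB=\dim A+\dim B-1$ and $G(AB)=F$. By the inequality above, the pairs with $\dim AB<\dim A+\dim B$ are precisely those obtained by taking a critical pair over a finite extension $G$ of $F$ and passing to $F$-subspaces of total codimension less than $[G:F]$. The analogue of Kemperman's problem is therefore the following.

\begin{problem}[{\cite[\S 8]{BSZ1}; see also \cite[\S 6]{NPSZ}}]\label{PROB}
Classify the critical pairs in a field extension.
\end{problem}

When $F$ is finite and $[L:F]$ is prime, Bachoc, Serra and Z\'emor showed that the non-degenerate critical pairs are geometric progressions \cite{BSZ1}. They obtained the same conclusion when there are no intermediate fields and $[L:F]-2$ is prime, and they used a conic over $\mathbb Q$ to show that it fails in general. The case $\dim A=2$ is treated in \cite{NPSZ}. When $A=B$ and $F$ is perfect and algebraically closed in $L$, small squares are related to Riemann--Roch spaces in \cite{BCZ,CZ}. A counterpart for MDS codes is given in \cite{MZ}.

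Inseparable extensions present two further obstacles. They can have infinitely many intermediate fields. Moreover, extending scalars to an algebraic closure produces a non-reduced algebra, and Kneser's inequality is false for general algebras of this kind.\footnote{Let $R$ be Stanley's graded Gorenstein algebra with Hilbert function $(1,13,12,13,1)$ \cite{Sta}, and let $A=R_0+R_1$. Then $\dim A^2=26<2\dim A-1$, although only scalars stabilize $A^2$.} One inseparable case has been studied in depth, in a different language. If $k$ has characteristic $2$, then $k^2$-subspaces of $k$ are the value sets of quasilinear quadratic forms. Scully analyses their small products in \cite[\S 4.3]{Scu}, in order to control isotropy over function fields of quadrics.

We solve Problem \ref{PROB} with no hypothesis on $L/F$. By a \emph{conic} we mean a regular projective curve $X$ over $F$ with $H^0(X,\cO_X)=F$ and $H^1(X,\cO_X)=0$.

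\begin{theorem}\label{THMmain}
The pair $(A,B)$ is critical if and only if one of the following holds after multiplying $A$ and $B$ by non-zero elements of $L$ and possibly interchanging them:
\begin{enumerate}
\item $A=F$ and $G(B)=F$.
\item $A$ is a proper subspace of a finite extension $M\subseteq L$ of $F$, $G(A)=F$, and $B=A^\perp$ for the form $(x,y)\mapsto\lambda(xy)$ on $M$, where $\lambda\colon M\to F$ is non-zero and $F$-linear.
\item There are a conic $X$, a closed or generic point $P\in X$ with residue field $M\subseteq L$, and line bundles $\cA,\cB$ of degrees $r,s\geq1$ with $[M:F]\geq r+s+3$, such that $A$ and $B$ are the images of $H^0(X,\cA)$ and $H^0(X,\cB)$ in the fibres at $P$, each identified with $M$.
\item There are a finite extension $H\subseteq L$ of $F$ with $H\neq F$, and a critical pair $(A_0,B_0)$ in $H/F$, such that $A=A_1\oplus A_0$ and $B=B_1\oplus B_0$. Here $A_1$ and $B_1$ are $H$-subspaces of one of the following kinds:
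\begin{itemize}
\item[$\mathrm{(i)}$] $A_1=0$, $B_1\neq0$ and $B_1\cap H=0$;
\item[$\mathrm{(ii)}$] for a finite extension $M\subseteq L$ of $H$ and an $H$-linear map $\mu\colon M\to H$ with $\mu(1)\neq0$, we have $0\neq A_1\subseteq\ker\mu$, $G(A_1)=H$, and $B_1=(A_1\oplus H)^\perp$ for the form $(x,y)\mapsto\mu(xy)$ on $M$;
\item[$\mathrm{(iii)}$] $A_1=Hx+\dots+Hx^r$ and $B_1=Hx+\dots+Hx^s$, where $r,s\geq1$ and $[H(x):H]\geq r+s+2$.
\end{itemize}
\end{enumerate}
\end{theorem}

In case (4), we have $\dim A_0+\dim B_0<\dim A+\dim B$. Every critical pair is therefore reached from one of type (1), (2) or (3) by finitely many lifts. If $X=\mathbb P^1$, then (3) says that $A$ and $B$ are spanned by geometric progressions with a common ratio. This is automatic when $F$ is finite. A first consequence is the general form of the linear Vosper theorem.

\begin{corollary}
Suppose that no finite extension of $F$ lies strictly between $F$ and $L$. If $\dim A,\dim B\geq2$ and $\dim AB=\dim A+\dim B-1\leq[L:F]-2$, then $(A,B)$ is of type $(3)$. If $[L:F]$ is finite and odd, then $A$ and $B$ are spanned by geometric progressions with a common ratio.
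\begin{proof}
Since $AB\neq L$, the pair is critical. The hypotheses exclude (1) and (4). In case (2) we would have $M=L$ and $\dim AB=[L:F]-1$. Finally, a conic with a closed point of odd degree is isomorphic to $\mathbb P^1$ (see \S\ref{SUBconics}).
\end{proof}
\end{corollary}

Now let $k$ be a field of characteristic $p$. Anisotropic quasilinear $p$-forms over $k$ correspond to finite-dimensional $k^p$-subspaces of $k$, and the anisotropic part of a tensor product corresponds to the product of the subspaces \cite{Hof}. The next statement thus describes all pairs of such forms with $\dim(\phi\otimes\psi)_{\mathrm{an}}<\dim\phi+\dim\psi$.

\begin{corollary}
Suppose that $F$ has characteristic $p$ and that $L^p\subseteq F$. If $p\leq3$, then every critical pair is obtained from one of type $(1)$ or $(2)$ by lifts of kinds $\mathrm{(i)}$ and $\mathrm{(ii)}$. If $p\geq5$, one must also allow lifts of kind $\mathrm{(iii)}$ with $r+s\leq p-2$, and pairs of type $(3)$ with $X=\mathbb P^1$ and $r+s\leq p-3$.
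\begin{proof}
In (4)(iii), we have $4\leq r+s+2\leq[H(x):H]=p$. In (3), $M$ is the residue field of a point of a plane curve, so it is generated by two elements. Since $[M:F]\geq5$, the prime $p$ is odd. Then $P$ has odd degree, so $X=\mathbb P^1$ and $[M:F]=p$.
\end{proof}
\end{corollary}

Let us describe the proof and its sources. Scully's idea is to show that one factor lies, with small codimension, in a multiple of the norm form of the other, and then to run the same argument on the complementary forms inside that multiple \cite[\S\S 4.1, 4.3]{Scu}. In Proposition \ref{PROPcomplement}, we carry this out for an arbitrary field extension, with annihilators in place of complementary bilinear forms. We then show that the resulting structure passes from either member of a critical pair to the other. This isolates the ``indecomposable'' pairs, which do not occur in the setting of \cite{Scu}, and we prove that they lie on conics. The last step uses the atoms and Sidon spaces of \cite{BSZ1}, which go back to Hamidoune. The linear programming bound over finite fields used there is replaced by a direct construction of the curve. Duality for subspaces also appears in \cite{BSZ1,BSZ2}, and the symmetric treatment of a pair and its complement follows the approach to Kemperman's theorem in \cite{BDM}.

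\section{Preliminaries on Products of Subspaces}\label{SECprelim}

We fix a field extension $L/F$. Unless stated otherwise, \emph{subspace} means finite-dimensional $F$-subspace, and $\dim$ means dimension over $F$.

\subsection{Basic Notions}
Let $H$ be an extension field of $F$, let $V$ be an $H$-vector space, and let $W\subseteq V$ be a non-zero subspace. Set $G_H(W)=\{g\in H\mid gW\subseteq W\}$. This is a finite extension of $F$, and we write $G(W)$ for it when $H=V=L$. Let $W_H$ be the largest $H$-subspace contained in $W$, and set
\[ \delta_H(W)=\dim(HW/W),\qquad \kappa_H(W)=\dim_H(HW/W_H). \]
Thus $\kappa_H(W)=0$ if and only if $W$ is $H$-stable. If $\kappa_H(W)=1$ and $y\in W\setminus W_H$, then
\[ W=W_H\oplus yW_0\quad\text{with}\quad 1\in W_0\subsetneq H. \]
In this case $\delta_H(W)<[H:F]$, provided that $H/F$ is finite.

For a non-zero subspace $W\subseteq L$, let $N(W)$ be the field generated over $F$ by the ratios of non-zero elements of $W$. We will often use the following observation about intermediate fields $H$:
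\begin{equation}\label{EQcore}
\text{if $\kappa_H(W)=1$ and $N(W)\not\subseteq H$, then $W_H\neq0$ and $H/F$ is finite.}
\end{equation}

\subsection{Kneser's Theorem}
The only result on products that we import is the following.

\begin{theorem}[{\cite[Thm. 3]{BSZ2}}]\label{THMkneser}
Let $V$ be an $H$-vector space, let $A\subseteq H$ and $B\subseteq V$ be non-zero subspaces, and set $G=G_H(AB)$. Then $\dim AB\geq\dim GA+\dim GB-[G:F]$.
\end{theorem}

The cited theorem shows that two subspaces of a field satisfy $\dim AB\geq\dim A+\dim B-1$ unless $AB$ is stable under a proper extension of the base field. To get the form above, embed $HB$ in the rational function field $H(t)$. The stabilizer of $AB$ there is algebraic over $F$, and hence equals $G$. Now apply the cited theorem to $GA$ and $GB$ over $G$. In particular,
\begin{equation}\label{EQholes}
\text{if $\dim AB<\dim A+\dim B$, then $\delta_G(A)+\delta_G(B)<[G:F]$.}
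\end{equation}

In the situation of Theorem \ref{THMkneser}, we say that $(A,B)$ is \emph{critical over $H$} if $\dim AB=\dim A+\dim B-1$ and $G_H(AB)=F$. The base field is still $F$ here. A critical pair in $L/F$ has this property for every intermediate field $H$ containing $A$.

\begin{lemma}\label{LEMsat}
If $(A,B)$ is critical over $H$, then $G_H(A)=G_H(B)=F$, and $B$ contains every $y\in V$ with $Ay\subseteq AB$.
\begin{proof}
Any element stabilizing $A$ or $B$ stabilizes $AB$. If $Ay\subseteq AB$, then $A(B+Fy)=AB$, and Theorem \ref{THMkneser} gives $\dim(B+Fy)\leq\dim B$.
\end{proof}
\end{lemma}

\subsection{Complements}
Suppose that $H/F$ is finite and that $V$ is finite-dimensional. Then $V^*=\mathrm{Hom}_F(V,F)$ is an $H$-vector space. The annihilator $W^\perp\subseteq V^*$ of a subspace $W$ satisfies $(W^\perp)_H=(HW)^\perp$ and $H\,W^\perp=(W_H)^\perp$. Thus $W$ and $W^\perp$ have the same stabilizer and the same value of $\kappa_H$.

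\begin{lemma}\label{LEMdual}
Suppose in addition that $H\neq F$ and that $(A,B)$ is critical over $H$. Set $C=(AB)^\perp$. Then $AC=B^\perp$, and $(A,C)$ is critical over $H$.
\begin{proof}
Since $AB$ is not $H$-stable, we have $C\neq0$. A vector $y$ is annihilated by $AC$ if and only if $Ay\subseteq AB$. Hence $AC=B^\perp$ by Lemma \ref{LEMsat}. It follows that $\dim AC=\dim V-\dim B=\dim A+\dim C-1$, and that $G_H(AC)=G_H(B)=F$.
\end{proof}
\end{lemma}

When $L/F$ is finite and non-trivial, we identify $L^*$ with $L$ using the form $\lambda(xy)$, where $\lambda\colon L\to F$ is non-zero and linear. We call $C=(AB)^\perp\subseteq L$ the \emph{complement} of the critical pair $(A,B)$. Changing $\lambda$ multiplies $C$ by a scalar. By the lemma, $(A,C)$ and $(B,C)$ are critical, with complements $B$ and $A$, and
\[ \dim A+\dim B+\dim C=[L:F]+1. \]

\subsection{Conics}\label{SUBconics}
We recall some standard facts (see \cite[Ch. 1]{Sti} and \cite[\S\S 7.3, 9.3]{Liu}). The conics over $F$ are the regular projective models of the function fields of genus $0$ with exact constant field $F$. They are also the regular plane curves of degree $2$. The dualizing sheaf $\omega$ of a conic $X$ has degree $-2$. A line bundle of degree $d\geq-1$ has $h^0=d+1$ and $h^1=0$. If $X$ has a line bundle of odd degree, then it has one of degree $1$, and so $X\cong\mathbb P^1$.

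Let $P\in X$ be a closed or generic point with residue field $L$. A subspace $A\subseteq L$ is a \emph{complete series at $P$} if there is a line bundle $\cA$ such that evaluation at $P$ maps $H^0(X,\cA)$ bijectively onto $A$, for some identification of the fibre with $L$. If $X=\mathbb P^1$ and $L\neq F$, then $L=F(x)$ for the coordinate $x$ of $P$. The complete series are then the scalar multiples of the spaces $F+Fx+\dots+Fx^d$ with $d<[L:F]$.

\section{Nearly Stable Subspaces and the Invariant $\kappa$}\label{SECkappa}

In this section we study the subspaces with $\kappa_H=1$ for some field $H$. These are the analogues of Kemperman's quasi-periodic sets.

\subsection{The Complementation Argument}
For quasilinear quadratic forms, the next result is contained in the proof of the tensor product theorem of \cite[\S 4.3]{Scu}.

\begin{proposition}\label{PROPcomplement}
Let $(A,B)$ be critical over $H$. If $1\in A$ and $H=F(A)\neq F$, then $\kappa_H(B)=1$.
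\begin{proof}
Set $a=\dim A$. For a subspace $Y$ of any $H$-vector space, set $\partial Y=\dim AY-\dim Y$. We first note that
\begin{equation}\label{EQhalf}
\partial Y\geq a/2\quad\text{unless $AY$ is $H$-stable.}
\end{equation}
Indeed, if $G=G_H(AY)\neq H$, then $A\not\subseteq G$, so $\dim GA\geq2[G:F]$. Theorem \ref{THMkneser} then gives $\partial Y\geq\dim GA-[G:F]\geq a/2$.

We may assume that $V=HB$. Since $B$ is not $H$-stable, there is a $y\in B$ with $Hy\not\subseteq B$. Set $B'=B\cap Hy$, and let $\bar B$ be the image of $B$ in $V/Hy$. By Lemma \ref{LEMsat}, we have $AB'\neq Hy$, and so $\partial B'\geq a/2$. On the other hand,
\[ \partial B'+\partial\bar B\leq\partial B=a-1. \]
By \eqref{EQhalf}, $A\bar B$ is $H$-stable, and hence equal to $V/Hy$. If $H/F$ is infinite, this forces $V=Hy$, and we are done. If $h=[H:F]$ is finite, we get
\[ \dim V=h+\dim\bar B+\partial\bar B\leq h+\dim B+a-1-\dim AB'\leq h+\dim B-1. \]
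In other words, $\delta_H(B)<h$.

We now pass to the complement $C=(AB)^\perp\subseteq V^*$. By Lemma \ref{LEMdual}, the pair $(A,C)$ is critical over $H$, so the same argument gives $\delta_H(C)<h$. We also have $C\subseteq AC=B^\perp$, whence $\dim C\leq\delta_H(B)<h$. Therefore $\dim HC<2h$, and $HC$ is a line over $H$. Since $HC=H\,B^\perp=(B_H)^\perp$, this proves that $\kappa_H(B)=1$.
\end{proof}
\end{proposition}

\subsection{Passing from One Factor to the Other}
The proposition treats the case where $A$ lies in an $H$-line. The remaining case with $\kappa_H(A)=1$ is the following.

\begin{proposition}\label{PROPtransfer}
Let $(A,B)$ be a critical pair in $L/F$, and let $H_0\neq F$ be an intermediate field with $\kappa_{H_0}(A)=1$ and $A_{H_0}\neq0$. Set $H=G(A_{H_0}B)$. Then $H_0\subseteq H\subsetneq L$, and:
\begin{enumerate}
\item $A_H=A_{H_0}$ and $(AB)_H=A_HB$;
\item $\kappa_H(A)=\kappa_H(B)=\kappa_H(AB)=1$;
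\item $\dim(AB)_H=\dim A_H+\dim B_H$.
\end{enumerate}
\begin{proof}
Set $A_1=A_{H_0}$, $W_1=A_1B$ and $h=[H:F]$. Since $HA_1B\subseteq AB$, Lemma \ref{LEMsat} gives $HA_1\subseteq A$. Thus $A_1=A_H$, and it follows that $H\neq L$ and $\kappa_H(A)=1$. After scaling, we can write $A=A_1\oplus A_0$ with $1\in A_0\subsetneq H$. Then $HAB=W_1+HB$.

Set $B_1=HB\cap W_1$. We have $AB_1\subseteq W_1$, so $B_1\subseteq B$ by Lemma \ref{LEMsat}. Let $Q=HB/B_1\cong HAB/W_1$. The space $AB/W_1$ contains a copy of $B/B_1$, which has dimension $\dim Q-\delta_H(B)$. By Theorem \ref{THMkneser},
\begin{equation}\label{EQW1}
\dim W_1\geq\dim A_1+\dim HB-h.
\end{equation}
Combining these two facts, we obtain
\[ \dim Q-\delta_H(B)\leq\dim AB-\dim W_1\leq\dim A_0+h-1-\delta_H(B). \]
Hence $\dim Q<2h$. Since neither $B$ nor $AB$ is $H$-stable, $Q$ is a line over $H$, $B_H=B_1$ and $(AB)_H=W_1$. This proves (1) and (2).

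Scale $B$ so that $B=B_1\oplus B_0$ with $B_0\subseteq H$. Then $AB=W_1\oplus A_0B_0$. The field $G(A_0B_0)$ lies in $H$ and so stabilizes $AB$. It therefore equals $F$, and $\dim A_0B_0\geq\dim A_0+\dim B_0-1$. This gives $\dim W_1\leq\dim A_1+\dim B_1$. The reverse inequality is \eqref{EQW1}.
\end{proof}
\end{proposition}

We also need a numerical criterion for $\kappa_H$ to equal $1$.

\begin{lemma}\label{LEMrank}
Let $(A,B)$ be a critical pair in $L/F$, and let $H$ be an intermediate field of finite degree $h>1$ over $F$. If $\delta_H(A)+\delta_H(B)<2h$, then $\kappa_H(A)=1$ or $\kappa_H(B)=1$.
\begin{proof}
Fix a non-zero $F$-linear map $\lambda_0\colon H\to F$. Every $F$-linear form on $HAB$ can be written uniquely as $\lambda_0\circ\varphi$ with $\varphi\colon HAB\to H$ linear over $H$. Let $\Phi$ be the group of those $\varphi$ for which $\lambda_0\circ\varphi$ vanishes on $AB$. It is non-zero, because $AB$ is not $H$-stable.

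Let $\varphi\in\Phi$, and let $\rho$ be the rank of the $H$-bilinear form $\varphi(xy)$ on $HA\times HB$. The $F$-bilinear form $\lambda_0(\varphi(xy))$ has rank $\rho h$ and vanishes on $A\times B$. Thus $\rho h\leq\delta_H(A)+\delta_H(B)$, and so $\rho\leq1$.

Fix a non-zero member of $\Phi$, with associated form $\alpha\otimes\beta$. Every other associated form has rank at most $1$, and so does its sum with $\alpha\otimes\beta$. It therefore has the shape $\alpha\otimes\beta'$ or $\alpha'\otimes\beta$. A group is not the union of two proper subgroups, so by symmetry we can assume that all have the first shape. Then $(\ker\alpha)B\subseteq AB$, and Lemma \ref{LEMsat} gives $\ker\alpha\subseteq A$. Hence $\kappa_H(A)=1$.
\end{proof}
\end{lemma}

\begin{corollary}\label{CORrank}
Let $(A,B)$ be a critical pair in $L/F$, and let $H_0\neq F$ be a finite extension of $F$ in $L$ with $H_0AB\neq L$ and $\delta_{H_0}(AB)<[H_0:F]$. Then $H=G(H_0AB)$ is different from $L$, and $\kappa_H(A)=1$ or $\kappa_H(B)=1$.
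\begin{proof}
We have $HAB=H_0AB\neq L$. With $h=[H:F]$, Theorem \ref{THMkneser} gives
\[ \dim HA+\dim HB-h\leq\dim HAB\leq\dim A+\dim B-1+(h-1). \]
Now apply Lemma \ref{LEMrank}.
\end{proof}
\end{corollary}

\subsection{Indecomposable Subspaces and Lifts}

\begin{definition}
A subspace $S\subseteq L$ is \emph{decomposable} if $\kappa_H(S)=1$ for some field $H$ with $F\subsetneq H\subsetneq L$, and \emph{indecomposable} otherwise. A critical pair $(A,B)$ is \emph{proper} if $A$, $B$ and $L/AB$ all have dimension at least $2$.
\end{definition}

If $L/F$ is finite and $(A,B)$ is proper with complement $C$, then $(A,C)$ and $(B,C)$ are proper as well.

\begin{corollary}\label{CORlinked}
Let $(A,B)$ be a proper critical pair. If $A$ is indecomposable, then $N(A)=L$ and $B$ is indecomposable.
\begin{proof}
If $N(A)\neq L$, then $\kappa_{N(A)}(A)=1$, so $A$ is decomposable. Suppose now that $B$ is decomposable. If $N(B)\neq L$, then $A$ is decomposable by Proposition \ref{PROPcomplement}. If $N(B)=L$, the same follows from \eqref{EQcore} and Proposition \ref{PROPtransfer}.
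\end{proof}
\end{corollary}

\begin{lemma}\label{LEMlift}
Let $H$, $A_1$ and $B_1$ be as in one of the three parts of Theorem $\ref{THMmain}\,(4)$, and let $A_0,B_0\subseteq H$ be non-zero subspaces. Then $(A_1\oplus A_0,B_1\oplus B_0)$ is critical if and only if $(A_0,B_0)$ is.
\begin{proof}
Write $(A,B)$ for the first pair, and set $W_1=A_1B+AB_1$. In case (i), $W_1=B_1$. In case (iii), $W_1=Hx+\dots+Hx^{r+s}$. In case (ii), we have $HB=B_1\oplus H=A_1^\perp$, and $(A_1A_1^\perp)^\perp=G(A_1)=H$. Thus $A_1B=\ker\mu$, and so $W_1=\ker\mu$. In every case, $W_1$ is an $H$-subspace with
\[ AB=W_1\oplus A_0B_0,\qquad W_1\cap H=0,\qquad \dim W_1=\dim A_1+\dim B_1. \]
It remains to compare stabilizers. If $A_0B_0=H$, then neither pair is critical. Otherwise $(AB)_H=W_1$, and any $g\in G(AB)$ preserves both $W_1$ and $HAB$. The $H$-line $HAB/W_1$ is then a vector space over $H(g)$, so $g\in H$. It follows that $G(AB)=G(A_0B_0)$.
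\end{proof}
\end{lemma}

\section{Main Results}\label{SECmain}

The classification rests on the following two statements.

\begin{theorem}\label{THMconic}
Let $(A,B)$ be a proper critical pair in $L/F$, with $A$ indecomposable. Then there are a conic over $F$ and a point $P$ on it with residue field $L$, such that $A$ and $B$ are complete series at $P$.
\end{theorem}

\begin{proposition}\label{PROPseries}
Let $P$ be a point of a conic with residue field $L$, and let $A$ be a complete series at $P$ with $\dim A\geq2$. If $B\subseteq L$ is a non-zero subspace with $\dim AB=\dim A+\dim B-1$ and $AB\neq L$, then $B$ is a complete series at $P$.
\end{proposition}

We first deduce the necessity of the conditions in Theorem \ref{THMmain}. Their sufficiency is checked in \S\ref{SECexamples}.

\begin{proof}[Proof of necessity in Theorem \ref{THMmain}]
Let $(A,B)$ be critical. If one of the two spaces is a line, we are in case (1). We may therefore assume that $\dim A,\dim B\geq2$. After scaling and shrinking $L$, we may also assume that $1\in A\cap B$ and $L=F(A,B)$. When $L/F$ is finite, let $C$ be the complement of $(A,B)$, with $\lambda$ chosen so that $1\in C$. By Lemma \ref{LEMlift}, the pair $(A_0,B_0)$ in (4) is automatically critical, so in that case we only need to identify $A_1$ and $B_1$.

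\medskip\noindent\emph{Case 1: $N(A)\neq L$ or $N(B)\neq L$.} Say $H=N(A)\neq L$. Then $B\not\subseteq H$, and $\kappa_H(B)=1$ by Proposition \ref{PROPcomplement}. By \eqref{EQcore}, $B_H\neq0$ and $H/F$ is finite. After scaling $B$, we are in case (4)(i).

\medskip\noindent\emph{Case 2: $N(A)=N(B)=L$, the extension $L/F$ is finite, and $H_0=N(C)\neq L$.} If $C=F$, then $B=A^\perp$ and we are in case (2). Otherwise, Proposition \ref{PROPcomplement} applied to $(C,A)$ gives $\kappa_{H_0}(A)=1$, and $A_1=A_{H_0}$ is non-zero by \eqref{EQcore}. Set $H=G(A_1)$. Then $C\subseteq H$, $A_H=A_1$ and $\kappa_H(A)=1$. Since $A=(BC)^\perp$ and $B=(AC)^\perp$, we have
\[ A_H=(HB)^\perp,\qquad B_H=(HA)^\perp. \]
In particular, $\kappa_H(B)=1$.

Write $\lambda=\lambda_0\circ\mu$, where $\mu\colon L\to H$ is $H$-linear and $\lambda_0\colon H\to F$ is $F$-linear. An $H$-subspace has the same orthogonal for $\lambda$ and for $\mu$. Choose $x\in A\setminus A_H$ and $y\in B\setminus B_H$. Then $\mu(xy)\neq0$, since otherwise $x$ would be orthogonal to $B_H+Hy=HB$. Replacing $A$, $B$ and $\mu$ with $x^{-1}A$, $y^{-1}B$ and $z\mapsto\mu(xyz)$ puts us in case (4)(ii).

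\medskip\noindent\emph{Case 3: $N(A)=N(B)=L$, and $N(C)=L$ if $L/F$ is finite.} The pair is now proper. If $A$ is indecomposable, Theorem \ref{THMconic} puts us in case (3). Suppose that $A$ is decomposable. Let $\mathcal H$ be the set of fields $H$ with $F\subsetneq H\subsetneq L$ such that $\kappa_H(A)=1$ or $\kappa_H(B)=1$. By \eqref{EQcore}, their degrees over $F$ are bounded. Choose $H\in\mathcal H$ of maximal degree $h$.

Apply Proposition \ref{PROPtransfer} to a factor with $\kappa_H=1$, and then to the other factor. By maximality, the field produced is $H$ both times. Thus $\kappa_H(A)=\kappa_H(B)=\kappa_H(AB)=1$, and
\[ W_1:=(AB)_H=A_HB=AB_H,\qquad G(W_1)=H,\qquad \dim_HW_1=r+s, \]
where $r=\dim_HA_H\geq1$ and $s=\dim_HB_H\geq1$. If $L/F$ is finite, then $\kappa_H(C)=1$, so $(HAB)^\perp=C_H\neq0$ by \eqref{EQcore}. In all cases, therefore, $HAB\neq L$ and $[L:H]\geq r+s+2$. Corollary \ref{CORrank} and maximality give $G(HAB)=H$. We conclude that
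\begin{equation}\label{EQthree}
(HA,HB),\qquad(A_H,HB),\qquad(HA,B_H)
\end{equation}
are critical pairs in the extension $L/H$, and that none has product $L$.

We claim that $HB$ is indecomposable in $L/H$. If not, apply \eqref{EQcore} and Proposition \ref{PROPtransfer} to $(HB,HA)$, with base field $H$. We obtain a field $H'$ of finite degree $h'$ over $F$, with $H\subsetneq H'\subsetneq L$ and $\kappa_{H'}(HA)=\kappa_{H'}(HB)=1$. Then
\[ \delta_{H'}(A)=\delta_H(A)+\delta_{H'}(HA)\leq(h-1)+(h'-h)<h', \]
and likewise for $B$. By Lemma \ref{LEMrank}, $H'\in\mathcal H$. This contradicts maximality and proves the claim.

If $r\geq2$, then $(HB,A_H)$ is proper in $L/H$, and Theorem \ref{THMconic} shows that $HB$ is a complete series on a conic over $H$. If $r=1$, then $HA=H+Hx$ with $L=H(x)$, so $HA$ is a complete series on $\mathbb P^1_H$. In either case, Proposition \ref{PROPseries} shows that all four spaces in \eqref{EQthree} are complete series at the same point. Their degrees include $r$ and $r-1$, so the conic is $\mathbb P^1_H$.

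Let $x$ be the coordinate of the point, and set $\Pi_d=H+Hx+\dots+Hx^d$. After scaling, we have
\[ HA=\Pi_r,\quad HB=\Pi_s,\quad A_H=f\,\Pi_{r-1},\quad B_H=g\,\Pi_{s-1}, \]
with $f\in\Pi_r$ and $g\in\Pi_s$. If $f$ had degree $d\geq2$, then $x^{r+1-d}f\in A_H$ would have degree $r+1<[L:H]$, and so would not lie in $\Pi_r$. Hence $f\in\Pi_1$, and similarly $g\in\Pi_1$. Since $f\,\Pi_{r+s-1}=W_1=g\,\Pi_{r+s-1}$, we have $f/g\in H$. Choose $f'$ with $\Pi_1=Hf+Hf'$. Dividing $A$ by $(f')^r$ and $B$ by $(f')^s$, and replacing $x$ with $f/f'$, we arrive at case (4)(iii).
\end{proof}

\subsection{Complete Series in Critical Pairs}

\begin{proof}[Proof of Proposition \ref{PROPseries}]
Set $a=\dim A$ and $b=\dim B$. Let $X$ be the conic and $\cA$ the line bundle defining $A$. Let $\mathcal E$ be the direct image of the structure sheaf under $\mathrm{Spec}\,L\to X$, and let $\cF$ be the kernel of the natural map $B\otimes\cO_X\to\mathcal E$. Then $H^0(\cF)=0$. The space $H^0(\cF\otimes\cA)$ is the kernel of the multiplication map $B\otimes A\to L$, and so has dimension $(a-1)(b-1)$.

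If $P$ is the generic point, then $\cF$ has rank $b-1$, and we set $\cG=\cF$. If $P$ is closed, then $\cF$ has rank $b$ and $H^1(\cF\otimes\cA)=L/AB\neq0$. Serre duality gives a non-zero map $\cF\to\omega\otimes\cA^{-1}$, and we let $\cG$ be its kernel. Since $H^0(\omega)=0$, in both cases $\cG$ is a vector bundle of rank $b-1$ with
\[ H^0(\cG)=0,\qquad h^0(\cG\otimes\cA)=(a-1)(b-1). \]

We claim that $H^1(\cG)=0$. Let $D$ be the divisor of a non-zero section of $\cA$, so that $\deg D=a-1>0$. The restriction map $H^0(\cG(D))\to H^0(\cG(D)|_D)$ is injective, and hence bijective by dimension count. Since $H^1(\cO_X)=0$, some section of $\cO_X(D)$ generates this bundle along $D$. Multiplying by its powers, we see that $H^0(\cG(jD))\to H^0(\cG(jD)|_D)$ is surjective for all $j\geq1$. The maps $H^1(\cG((j-1)D))\to H^1(\cG(jD))$ are therefore injective. Their targets vanish for large $j$, which proves the claim.

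The sheaf $\cB=(B\otimes\cO_X)/\cG$ thus has rank $1$ and satisfies $H^0(\cB)=B$. The kernel $\cF/\cG$ of $\cB\to\mathcal E$ is torsion-free, so the torsion of $\cB$ embeds in $\mathcal E$. If the torsion were non-zero, then $P$ would be closed and the torsion would equal $\mathcal E$. This would give $B=L$, which is impossible. Hence $\cB$ is a line bundle, and the map $\cB\to\mathcal E$ exhibits $B$ as a complete series at $P$.
\end{proof}

\subsection{Minimal Subspaces}
We now begin the proof of Theorem \ref{THMconic}. Call two subspaces \emph{partners} if they form a proper critical pair. Let $\mathcal S$ be the set of subspaces that can be joined to $A$ by a chain of partners. By Corollary \ref{CORlinked}, every $Y\in\mathcal S$ is indecomposable and has $N(Y)=L$. By Proposition \ref{PROPseries}, it suffices to show that one member of $\mathcal S$ is a complete series. Set $n=[L:F]\leq\infty$, and let $s$ be the least dimension of a member of $\mathcal S$.

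\begin{proposition}\label{PROPcd}
Let $S\in\mathcal S$ have dimension $s$, and let $Y\subseteq L$ be a non-zero subspace with $SY\neq L$. Then $\dim SY\geq\dim Y+s-1$. If equality holds, then $(S,Y)$ is critical.
\begin{proof}
Call a finite extension $H\neq F$ of $F$ in $L$ \emph{bad} if $HS\neq L$ and $\delta_H(S)<[H:F]$. By \eqref{EQholes}, it is enough to show that there are no bad fields. Suppose that $H$ is bad and of minimal degree $h$. Since $S$ is indecomposable, $\dim_HHS\geq2$, and so $s>h$.

Choose a partner $Y$ of $S$ with $\delta_H(Y)$ minimal. It is not $H$-stable, so after scaling we can assume that $1\in Y$ and $H\not\subseteq Y$. Set $Y^-=Y\cap H$ and $Y^+=Y+H$. We claim that
\begin{equation}\label{EQminus}
\dim Y^-S\geq\dim Y^-+s-1.
\end{equation}
If not, then $G_H(Y^-S)$ is bad by Theorem \ref{THMkneser} and \eqref{EQholes}. By minimality, it equals $H$. Then $HS\subseteq YS$, and Lemma \ref{LEMsat} gives $H\subseteq Y$, a contradiction.

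Now $Y^+S=YS+HS$ and $Y^-S\subseteq YS\cap HS$. By \eqref{EQminus},
\begin{equation}\label{EQplus}
\dim Y^+S-\dim YS\leq\dim HS-\dim Y^-S\leq h-\dim Y^-=\dim Y^+-\dim Y.
\end{equation}
In particular, $\dim Y^+S\leq\dim Y^++s-1$, and $YS$ has codimension at most $h-1$ in $Y^+S$. If $n<\infty$, then the complement of $(S,Y)$ lies in $\mathcal S$, so $\dim L/YS\geq s>h$. Hence $\dim L/Y^+S\geq2$ in all cases.

Set $H'=G(Y^+S)$. If $H'=F$, then $Y^+$ is a partner of $S$ with $\delta_H(Y^+)<\delta_H(Y)$, contrary to our choice. So $H'\neq F$, and $H'$ is bad by \eqref{EQholes}. Therefore $[H':F]\geq h$. Since $H'YS\subseteq Y^+S\neq L$, we get $\delta_{H'}(YS)\leq h-1<[H':F]$. Corollary \ref{CORrank} now shows that $S$ or $Y$ is decomposable, which is a contradiction.
\end{proof}
\end{proposition}

Following \cite{BSZ1}, we call a subspace $T$ of an extension field of $F$ a \emph{Sidon space} if $\dim(T\cap zT)\leq1$ for every element $z\notin F$ of that field. With Proposition \ref{PROPcd} in hand, the argument for atoms in that paper carries over. We give the details.

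\begin{lemma}\label{LEMsidon}
Let $S\in\mathcal S$ have dimension $s$, with $1\in S$, and let $x\in S\setminus F$. Then $S$ is a Sidon space, $S^2=S+xS$, $\dim S^2=2s-1$ and $\dim S^3\geq3s-2$.
\begin{proof}
Let $T$ be a partner of $S$ of least dimension $t\geq s$. If $n<\infty$, the complement of $(S,T)$ is also a partner of $S$. Hence $n\geq s+2t-1$ in all cases.

Suppose that $T^-=T\cap zT$ has dimension at least $2$ for some $z\notin F$. Since $G(T)=F$, we have $T^-\neq T$. The space $T^+=T+zT$ has dimension at most $2t-2$, so $\dim T^++s-1<n$. Proposition \ref{PROPcd} gives $\dim ST^+\geq\dim T^++s-1$, and then
\[ \dim ST^-\leq\dim(ST\cap zST)=2(s+t-1)-\dim ST^+\leq\dim T^-+s-1. \]
By the same proposition, $T^-$ is a partner of $S$. This contradicts the choice of $T$, so $T$ is a Sidon space.

It follows that $2t-1\leq\dim(T+xT)\leq\dim ST=s+t-1$. Hence $t=s$ and $ST=T+xT$. The roles of $S$ and $T$ are now symmetric, so $S$ is a Sidon space and Proposition \ref{PROPcd} applies to $T$. We have $S^2T=ST+xST$, and both summands contain $xT$. Therefore
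\[ \dim S^2T\leq2(2s-1)-s=3s-2<n. \]
Proposition \ref{PROPcd} for $T$ gives $\dim S^2\leq2s-1$. The Sidon property gives $\dim(S+xS)=2s-1$, so $S^2=S+xS$. Finally, Proposition \ref{PROPcd} for $S$ gives $\dim S^3\geq\min(n,3s-2)=3s-2$.
\end{proof}
\end{lemma}

\subsection{Construction of the Conic and the Proof of Theorem \ref{THMconic}}

\begin{proof}[Proof of Theorem \ref{THMconic}]
Let $S$ and $x$ be as in Lemma \ref{LEMsidon}, and choose a basis $1,x,y_1,\dots,y_{s-2}$ of $S$. Since $S^2=S+xS$, we can write
\[ y_iy_j=f_{ij}(x)+\sum_lg_{ijl}(x)\,y_l, \]
where the polynomials $f_{ij}$ and $g_{ijl}$ are symmetric in $i$ and $j$, with $\deg f_{ij}\leq2$ and $\deg g_{ijl}\leq1$.

Let $R$ be the free $F[\xi]$-module with basis $1,\eta_1,\dots,\eta_{s-2}$. Give it the commutative $F[\xi]$-bilinear multiplication with identity $1$ defined by
\[ \eta_i\eta_j=f_{ij}(\xi)+\sum_lg_{ijl}(\xi)\,\eta_l. \]
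Sending $\xi\mapsto x$ and $\eta_i\mapsto y_i$ defines a multiplicative $F$-linear map $\varepsilon\colon R\to L$. Let $R_d$ be the span of the $\xi^j$ with $j\leq d$ and the $\xi^j\eta_i$ with $j\leq d-1$. Then
\[ \dim R_d=d(s-1)+1,\qquad R_dR_{d'}=R_{d+d'},\qquad\varepsilon(R_d)=S^d. \]
Since $\dim S^3\geq3s-2=\dim R_3$, the map $\varepsilon$ is injective on $R_3$. The elements $(\eta_i\eta_j)\eta_l-\eta_i(\eta_j\eta_l)$ lie in $R_3\cap\ker\varepsilon$, and so vanish. Thus $R$ is associative.

Let $\mathfrak p$ be a minimal prime of $R$ contained in $\ker\varepsilon$. It consists of zero divisors, so $\mathfrak p\cap F[\xi]=0$. The fraction field $E$ of $R/\mathfrak p$ is then an extension of $F(\xi)$ of degree $e\leq s-1$. The image $\tilde S$ of $R_1$ in $E$ has dimension $s$, and $\varepsilon$ maps it bijectively onto $S$.

We claim that $\tilde S$ is a Sidon space in $E$. Suppose that $u_1=zv_1$ and $u_2=zv_2$, where $z\in E\setminus F$, all four vectors lie in $\tilde S$, and $v_1,v_2$ are linearly independent. Then $u_1v_2=u_2v_1$. Applying $\varepsilon$, we get $\varepsilon(u_1)/\varepsilon(v_1)=\varepsilon(u_2)/\varepsilon(v_2)$. This ratio is not in $F$, because $u_1$ and $v_1$ are linearly independent. This contradicts the Sidon property of $S$ and proves the claim.

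Let $D$ be the divisor of poles of $\xi$ in $E$. We have $\tilde S\subseteq\mathcal L(D)$, where $\mathcal L(D)$ is the Riemann--Roch space. Indeed, let $v$ be a place of $E$, and choose $i$ with $v(\eta_i)$ minimal. If $v(\eta_i)<\min(0,v(\xi))$, then every term in the expression for $\eta_i^2$ has valuation greater than $2v(\eta_i)$, which is impossible.

Let $H$ be the algebraic closure of $F$ in $E$, and set $h=[H:F]$. Then $h\leq e\leq s-1$, and $D$ has degree $e/h$ over $H$. Hence $\dim\mathcal L(D)\leq e+h$. For $z\in H$, both $\tilde S$ and $z\tilde S$ lie in $\mathcal L(D)$, and so
\[ \dim(\tilde S\cap z\tilde S)\geq2s-(s-1+h)\geq2. \]
By the claim, $H=F$.

Every non-zero subspace of $E$ now has stabilizer $F$, and Theorem \ref{THMkneser} gives $\dim\tilde S^d\geq d(s-1)+1=\dim R_d$. Thus $\mathfrak p=0$. If $g$ is the genus of $E$, then the Riemann--Roch theorem gives
\[ d(s-1)+1\leq\dim\mathcal L(dD)=de+1-g \]
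for large $d$. Since $e\leq s-1$, it follows that $e=s-1$ and $g=0$. Therefore $R_d=\mathcal L(dD)$ for all $d$.

Let $X$ be the conic with function field $E$. We have shown that $R$ is the coordinate ring of $X\setminus\mathrm{supp}\,D$. The homomorphism $\varepsilon$ defines a point $P\in X$ with residue field $N(S)=L$, and $S=\varepsilon(\mathcal L(D))$ is a complete series at $P$. This completes the proof.
\end{proof}

\section{Sufficiency in Theorem \ref{THMmain} and Examples}\label{SECexamples}

\subsection{Sufficiency}
We now check that all the pairs listed in Theorem \ref{THMmain} are critical.

\begin{proof}[Proof of sufficiency in Theorem \ref{THMmain}]
Case (1) is clear, and case (4) is Lemma \ref{LEMlift}. In case (2), we have $(AB)^\perp=G(A)=F$. Thus $AB$ is a hyperplane in $M$ with stabilizer $F$, and $\dim A+\dim B=[M:F]$.

Consider case (3). The field $F$ is algebraically closed in $F(X)$. By Theorem \ref{THMkneser}, for line bundles $\mathcal M$ and $\mathcal M'$ of non-negative degree,
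\[ H^0(\mathcal M)\,H^0(\mathcal M')=H^0(\mathcal M\otimes\mathcal M'). \]
Evaluation at $P$ is injective on the sections of any line bundle of degree less than $[M:F]$. Hence $\dim A=r+1$, $\dim B=s+1$ and $\dim AB=r+s+1$.

Let $g=[G(AB):F]$. Multiplying $AB$ by the image of $H^0(\omega^{-1})$ gives a $G(AB)$-stable space of dimension $r+s+3$. So $g$ divides $2$. If $g=2$, then $r+s$ is odd, so $X$ has a line bundle of degree $1$. Using this bundle instead, we find that $g$ divides both $r+s+1$ and $r+s+2$, which is absurd. Therefore $g=1$.
\end{proof}

\subsection{Examples}
We close with three examples in characteristic $2$. The first shows that non-smooth conics are needed.

\begin{example}
Let $F=\mathbb F_2(u,v)$, and let $X$ be the projective closure of the curve $1+vx^2+uy^2=0$. It is regular but nowhere smooth. The point
\[ y=u^{1/4},\qquad x=(1+u^{3/4})\,v^{-1/2} \]
has residue field $L=F(u^{1/4},v^{1/2})$, of degree $8$. If $A=F+Fx+Fy$, then $(A,A)$ is a critical pair of type (3). A smooth conic becomes $\mathbb P^1$ over its function field, so the pairs it defines become geometric progressions after a base change that keeps $L$ a field. No such base change exists here. If $L\otimes_FF'$ is a field, then it has degree $8$ over $F'$ and all its fourth powers lie in $F'$. It is therefore not a simple extension, and its generating subspace $A\otimes_FF'$ is not spanned by a progression.
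\end{example}

\begin{example}
Let $F$ be as above, let $H=F(\sqrt u)$, and let $L=H(x)$ with $x$ transcendental. If $A=F\oplus Hx$, then $A^2=F\oplus Hx\oplus Hx^2$ has dimension $5$. This is the lift of kind (iii) of the pair $(F,F)$. The only quadratic relation on $A$ defines a double line over an algebraic closure of $F$.
\end{example}

\begin{example}
Let $L=F(x,y,z)$ have degree $8$, with $x^2,y^2,z^2\in F$, and let $A=F+Fx+Fy+Fz$. Then $(A,A)$ is of type (2), where $\lambda$ is the coefficient of $xyz$. For linearly independent $a,b\in A$, the space $aA+bA$ is stable under the quadratic extension $F(a/b)$. It has even dimension, and so is never equal to the $7$-dimensional space $A^2$. Thus the identity $S^2=S+xS$ of Lemma \ref{LEMsidon} does not extend to all critical pairs, even for a general choice of $x$.
\end{example}

\end{document}
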